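\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}

\title[A Lipschitz involution without fixed points]{Inexact iterations as coordinates:\\ a Lipschitz involution of the Hilbert ball\\ without fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An involution of a closed convex set has a fixed point if its Lipschitz constant is smaller than $2$. We answer the old question of whether any restriction on the constant is needed: the closed unit ball $B$ of an infinite dimensional Hilbert space admits a Lipschitz involution that moves every point by at least a fixed distance. More precisely, $B$ is bi-Lipschitz equivalent to $S\times B$, where $S$ is the unit sphere. The proof uses recursive estimates for an inexact fixed point iteration to show that its errors and its trajectory are Lipschitz functions of each other on bounded sets. As a consequence, the fixed point thresholds for $n$-periodic Lipschitz maps are all finite, and for even $n$ they exceed $1$ by an amount of exact order $1/n$.
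\end{abstract}

\subjclass[2020]{Primary 47H09, 47H10; Secondary 46B80, 47J26, 57N20}
\keywords{Lipschitz involutions, periodic and rotative maps, minimal displacement, inexact Krasnosel'skii--Mann iterations, bi-Lipschitz equivalence}

\maketitle

\section{Introduction}
Let $C$ be a nonempty closed convex subset of a Banach space, and let $T:C\to C$ be an $\ell$-Lipschitz involution, so that $T^2=I$. Consider the Krasnosel'skii--Mann iteration
\begin{equation*}\tag{\textsc{km}}\label{eq:km}
u_{k+1}=(1-\alpha)\,u_k+\alpha\,Tu_k
\end{equation*}
with $\alpha=\frac12$. Since $T$ exchanges $u_k$ and $Tu_k$, the point $Tu_{k+1}$ is within distance $\frac{\ell}{2}\|u_k-Tu_k\|$ of each of them, and hence of their midpoint:
\begin{equation}\label{eq:goebel}
\|u_{k+1}-Tu_{k+1}\|\le\tfrac{\ell}{2}\,\|u_k-Tu_k\|.
\end{equation}
For $\ell<2$ the iterates therefore converge to a fixed point. This observation goes back to Goebel \cite{Go}, and it requires neither compactness nor any geometric property of the norm.

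When $\ell\ge2$ the estimate \eqref{eq:goebel} gives no convergence. To describe what may happen, for a Banach space $X$ and $n\ge 2$ let $\gamma_n(X)$ be the infimum of all $\ell$ for which some nonempty closed convex $C\subseteq X$ carries an $\ell$-Lipschitz self-map with $T^n=I$ and no fixed point. Let $\gamma_n$ be the infimum of $\gamma_n(X)$ over all $X$. Lower bounds for these constants have been improved many times. To our knowledge, however, no finite upper bound is known for any $n$ or any space. The basic question, discussed for instance in \cite{GK,KK,GP}, is whether a Lipschitz involution of a closed convex set can fail to have a fixed point. It has also remained open with uniform continuity in place of the Lipschitz condition.

Each of the two hypotheses is known to be insufficient by itself. Klee \cite{Kl} constructed continuous periodic maps of Hilbert space without fixed points. Lin and Sternfeld \cite{LS} showed that every noncompact bounded closed convex set has a Lipschitz self-map with positive minimal displacement. The purpose of this paper is to obtain both properties at once, on the Hilbert ball.

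\subsection{Summary of the paper}
Throughout, $H$ is a real Hilbert space of infinite dimension, with closed unit ball $B$ and unit sphere $S$. Products carry the Euclidean combination of the metrics of their factors. Our main result, proved in Section \ref{sec:3}, is the following.

\begin{theorem}\label{thm:main}
There is a bi-Lipschitz bijection $S\times B\to B$. Consequently there are a constant $K\geq1$ and an action $U\mapsto T_U$ of the orthogonal group of $H$ on $B$ such that each $T_U$ is $K$-Lipschitz and
\begin{equation}\label{eq:disp}
(\forall\, u\in B)\qquad \|u-T_Uu\|\ \ge\ \frac1K\,\inf_{m\in S}\|m-Um\|.
\end{equation}
In particular, $T=T_{-I}$ is a Lipschitz involution of $B$ with $\|u-Tu\|\ge 2/K$ for all $u\in B$.
\end{theorem}

\noindent{\sc Remark.} The involution has no approximate fixed points either. Thus \eqref{eq:goebel} cannot be extended to all $\ell$ by passing to a more elaborate iteration.

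\vspace{1ex}
Our estimates resemble the analysis by Bravo and Cominetti \cite{BC} of the inexact iteration
\begin{equation*}\tag{\textsc{ikm}}\label{eq:ikm}
z_{n+1}=(1-\alpha)\,z_n+\alpha\,(Rz_n+y_{n+1}),\qquad \alpha\in(0,1].
\end{equation*}
For a contraction $R$, they control all pairs of iterates by a two-index recursion. They solve it as a sum over paths, along which the errors $y_n$ are collected as rewards, and obtain a discrete convolution with a geometrically decaying sequence. We apply a two-index recursion to the \emph{difference of two runs}, and for a different purpose. The errors range over a linear space, whereas the limit of a run lies in the fixed point set of $R$, which need not be convex. An estimate that holds in both directions thus identifies a linear space with a space that has this set as a factor. We only need the case $\alpha=1$, where our recursion unrolls to a product form and the lattice path enumeration of \cite{BC} is not required.

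By the theorem of Nowak and Benyamini--Sternfeld \cite{No,BS}, there is a Lipschitz map $R_0:B\to S$ that is the identity on $S$. This is the only nonelementary result used in the proof of Theorem \ref{thm:main}. We set
\begin{equation}\label{eq:R}
Rz\triangleq\begin{cases}R_0(2z)&\text{if }\|z\|\le\frac12,\\ z/\|z\|&\text{if }\|z\|\ge\frac12,\end{cases}
\end{equation}
which is a Lipschitz retraction of $H$ onto $S$. The errors are taken in the Hilbert space
$$Y\triangleq\Big\{y=(y_n)_{n\ge0}\subseteq H:\ |y|^2\triangleq\sum_{n\ge0}4^n\|y_n\|^2<\infty\Big\},$$
which has the same Hilbert dimension as $H$. We call a bijection \emph{tame} if both it and its inverse are Lipschitz on bounded sets. Tame maps preserve boundedness, so their compositions are tame. Section \ref{sec:2} establishes the following change of coordinates.

\begin{theorem}\label{thm:coord}
For $y\in Y$, let $z_0=y_0$ and $z_{n+1}=Rz_n+y_{n+1}$. Then $z_n$ converges to a point $m\in S$, and $x=(z_n-m)_{n\ge0}$ belongs to $Y$. The map $y\mapsto(m,x)$ is a tame bijection from $Y$ onto $S\times Y$.
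\end{theorem}

Replacing $m$ by $-m$ already gives an involution of $Y$ without fixed points. However, Theorem \ref{thm:coord} provides neither a global Lipschitz constant nor a bounded invariant convex set. Section \ref{sec:3} addresses both issues. We first modify the coordinates so that they commute with a dilation near infinity, and then use an inversion to fill in the point at infinity.

Section \ref{sec:4} derives the consequences for periodic maps.

\begin{theorem}\label{thm:gamma}
Let $K$ be as in Theorem \ref{thm:main}. For every $n\ge2$ and every divisor $p\ge2$ of $n$,
$$1+\frac1{3n}\ \le\ \gamma_n\ \le\ \gamma_n(H)\ \le\ K^{p/n}.$$
In particular $\sup_n\gamma_n(H)\le K$, and along the even integers both $\gamma_n-1$ and $\gamma_n(H)-1$ are of exact order $1/n$.
\end{theorem}

The new part is the upper bound. The lower bound follows from a standard type of argument, which we include to identify the order. We also obtain a globally Lipschitz involution of the whole space $H$ without fixed points (Proposition \ref{prop:whole}).

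\subsection{Related work}
After Goebel's paper \cite{Go}, Kirk \cite{Ki} showed that $\gamma_n>1$ for all $n$. Goebel and Koter \cite{GKo} studied the larger class of rotative maps, which satisfy $\|u-T^nu\|\le a\|u-Tu\|$ with $a<n$. The survey \cite{KK} describes examples without fixed points for $n=2$ and $a>1$, while periodic maps correspond to $a=0$. Our examples are rotative for every $a\ge0$. In Hilbert space, Koter \cite{Ko} obtained $\gamma_2(H)\ge\sqrt{\pi^2-3}$. Further lower bounds are due to G\'ornicki and Pupka \cite{GP} and to P\'erez Garc\'ia and Fetter Nathansky \cite{PF}. Continuous involutions without fixed points, and the question of making them uniformly continuous, are considered by Goebel and Wo\'sko \cite{GW}.

Two of our tools come from topology. Toru\'nczyk \cite{To} proved that absolute retracts are topological factors of normed spaces. His idea of absorbing a retract into a sequence space by repeated retractions underlies Theorem \ref{thm:coord}. What we add is a Lipschitz estimate in both directions, which rests on the geometric weights and the smoothness of the sphere. The radial stretching in Section \ref{sec:3} is a Lipschitz version of a device familiar from the generalized Schoenflies theorem \cite{Br,Ma} and from the uniqueness of open cone neighborhoods \cite{Kw}. For background on the Lipschitz geometry of spheres and balls we refer to \cite[Chapter 9]{BL}.

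\section{Recursive estimates and error coordinates}\label{sec:2}
This section proves Theorem \ref{thm:coord}. We first estimate a single step started from the sphere, and then compare two runs through a recursion on pairs of indices.

Let $L\ge1$ be a Lipschitz constant for $R$, and let $\Gamma\triangleq4(L+1)$. By Cauchy--Schwarz, $\sum_n\|y_n\|\le2|y|$ for $y\in Y$. We will also use that, for nonnegative numbers $w_j$,
\begin{equation}\label{eq:conv}
\Big(\sum_{n\ge1}4^n\Big(\sum_{j\ge n}w_j\Big)^2\Big)^{1/2}\le\ 2\,\Big(\sum_{j\ge1}4^jw_j^2\Big)^{1/2}.
\end{equation}
Indeed, $2^n\sum_{j\ge n}w_j=\sum_{i\ge0}2^{-i}\,(2^{n+i}w_{n+i})$ is a convolution with a geometric kernel of total mass $2$, so \eqref{eq:conv} is the triangle inequality in $\ell^2$.

\subsection{One step from the sphere}
For $m\in S$ and $v\in H$ write $D(m,v)\triangleq R(m+v)-m$. The important feature of the next estimate is the factor $\|v\|$ in the dependence on $m$.

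\begin{lemma}\label{lem:step}
For all $m,m'\in S$ and $v,v'\in H$ we have $\|D(m,v)\|\le L\|v\|$ and
\begin{equation}\label{eq:step}
\|D(m,v)-D(m',v')\|\le L\,\|v-v'\|+\Gamma\,\|v\|\,\|m-m'\|.
\end{equation}
\end{lemma}
\begin{proof}
The map $D(m,\cdot)$ is $L$-Lipschitz and vanishes at $0$. This gives the first bound and reduces \eqref{eq:step} to the case $v'=v$. If $\|v\|\ge\frac14$, then
$$\|D(m,v)-D(m',v)\|\le(L+1)\|m-m'\|\le\Gamma\,\|v\|\,\|m-m'\|.$$

Suppose that $\|v\|<\frac14$. The segments $[m,m+v]$ and $[m',m'+v]$ lie in $\Omega=\{\|z\|\ge\frac34\}$. Near this set $R$ coincides with $N(z)=z/\|z\|$, whose derivative is
$$N'(z)=\frac{1}{\|z\|}\big(I-N(z)\otimes N(z)\big).$$
On $\Omega$ the map $\frac34N$ is the metric projection onto a ball, so $N$ is $\frac43$-Lipschitz there. Also $1/\|z\|$ is $\frac{16}9$-Lipschitz and at most $\frac43$ on $\Omega$. Hence $N'$ is Lipschitz on $\Omega$ in operator norm, with constant $\frac{16}{9}+\frac43\cdot\frac83\le8\le\Gamma$. The conclusion follows from $D(m,v)=\int_0^1N'(m+sv)\,v\,ds$.
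\end{proof}

\subsection{Recursive estimates for two runs}
Let $(z_n)$ be the run driven by $y\in Y$, and put $m_n\triangleq Rz_n\in S$. Then
\begin{equation}\label{eq:incr}
m_0=Ry_0,\qquad m_j-m_{j-1}=D(m_{j-1},y_j)\quad\text{for }j\ge1.
\end{equation}
For a second run driven by $y'\in Y$, and for $0\le k\le n$, define
$$c_{k,n}\triangleq\|(m_n-m_k)-(m'_n-m'_k)\|,\qquad\delta_n\triangleq\|m_n-m'_n\|,\qquad\varepsilon_n\triangleq\|y_n-y'_n\|.$$

\begin{lemma}\label{lem:rec}
Suppose that $|y|\le r$, and let $M_r\triangleq2L\,e^{2\Gamma r}$. Then $\delta_n\le M_r|y-y'|$ for all $n$. Moreover, there are numbers $w_j\ge0$ such that $c_{k,n}\le\sum_{j=k+1}^nw_j$ for all $0\le k\le n$, and
\begin{equation}\label{eq:w}
\Big(\sum_{j\ge1}4^jw_j^2\Big)^{1/2}\le(L+\Gamma M_r\,r)\,|y-y'|.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:incr} and Lemma \ref{lem:step}, for $0\le k<n$ we have
\begin{equation}\label{eq:rec}
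c_{k,n}\le c_{k,n-1}+L\varepsilon_n+\Gamma\|y_n\|\,\delta_{n-1},\qquad c_{k,k}=0.
\end{equation}
In particular $\delta_n\le\delta_{n-1}+c_{n-1,n}\le(1+\Gamma\|y_n\|)\,\delta_{n-1}+L\varepsilon_n$, while $\delta_0\le L\varepsilon_0$. Unrolling this inequality, the term $L\varepsilon_i$ is counted once for each subset of $\{i+1,\ldots,n\}$, with a factor $\Gamma\|y_j\|$ for every index $j$ in the subset. Thus
$$\delta_n\le L\sum_{i=0}^n\varepsilon_i\prod_{j=i+1}^n\big(1+\Gamma\|y_j\|\big)\le 2L\,|y-y'|\,e^{2\Gamma r}.$$
Substituting into \eqref{eq:rec}, we may take $w_j=L\varepsilon_j+\Gamma M_r|y-y'|\,\|y_j\|$, and these numbers satisfy \eqref{eq:w}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:coord}}
\begin{proof}
By \eqref{eq:incr} we have $\|m_j-m_{j-1}\|\le L\|y_j\|$, so $m_n$ converges to some $m\in S$. The sequence $z_{n}=m_{n-1}+y_n$ has the same limit, and
\begin{equation}\label{eq:x}
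x_0=y_0-m,\qquad x_n=y_n-(m-m_{n-1})\quad\text{for }n\ge1.
\end{equation}
Since $\|m-m_{n-1}\|\le L\sum_{j\ge n}\|y_j\|$, the bound \eqref{eq:conv} shows that $x\in Y$.

Now let $|y|,|y'|\le r$. Lemma \ref{lem:rec} gives $\|m-m'\|\le M_r|y-y'|$. Letting the second index tend to infinity in the estimate for $c_{n-1,\cdot}$, it also gives
$$\|(m-m_{n-1})-(m'-m'_{n-1})\|\le\sum_{j\ge n}w_j.$$
Combining this with \eqref{eq:x}, \eqref{eq:conv} and \eqref{eq:w}, we obtain
$$|x-x'|\le\big(1+M_r+2(L+\Gamma M_r\,r)\big)\,|y-y'|.$$
Hence $y\mapsto(m,x)$ is Lipschitz on bounded sets.

For the inverse, given $(m,x)\in S\times Y$, define $y=h_0(m,x)$ by
\begin{equation}\label{eq:h0}
y_0=m+x_0,\qquad y_{n+1}=x_{n+1}-D(m,x_n).
\end{equation}
Lemma \ref{lem:step} gives $|y|\le1+(1+2L)|x|$, so $y\in Y$. The equations \eqref{eq:h0} say precisely that $z_n=m+x_n$ is the run driven by $y$, and this run converges to $m$ because $x_n\to0$. Thus $h_0$ is a two-sided inverse of $y\mapsto(m,x)$. Finally, \eqref{eq:step} yields
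$$|h_0(m,x)-h_0(m',x')|\le(1+2\Gamma|x|)\,\|m-m'\|+(1+2L)\,|x-x'|,$$
so $h_0$ is Lipschitz on bounded sets as well.
\end{proof}

\section{From tame coordinates to the ball}\label{sec:3}
In this section $V$ denotes either $Y$ or the half-space $Y\times[0,\infty)$ of the Hilbert space $Y\oplus\RR$, and its norm is written $\|\cdot\|$. Put $W\triangleq S\times V$. In both cases Theorem \ref{thm:coord} provides a tame bijection
$$h:W\to V,$$
namely $h_0$ or $h_0\times\mathrm{id}$. For $p=(m,x)\in W$ and $r>0$ we write
$$\rho(p)\triangleq\|x\|,\qquad\varphi(p)\triangleq(m,2x),\qquad W_r\triangleq\{\rho\le r\},\qquad V_r\triangleq\{v\in V:\|v\|\le r\}.$$
A subset of $W$ (resp.\ of $V$) is called \emph{annular} if $\rho$ (resp.\ the norm) is bounded and bounded away from zero on it. The elementary metric facts used below are collected in Appendix \ref{app}.

\subsection{Normalization at infinity}
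If $\beta$ is an increasing homeomorphism of $[0,\infty)$ with finitely many affine pieces, the radial map $x\mapsto\beta(\|x\|)\,x/\|x\|$, with $0\mapsto0$, is a bi-Lipschitz bijection of $V$. We call $\beta$ its \emph{profile}. Acting on the second coordinate, it also defines a bi-Lipschitz bijection of $W$. By composing radial maps of the two spaces, we can pass from the dilation of $W$ to a dilation of $V$.

\begin{lemma}\label{lem:norm}
There are a tame bijection $g:W\to V$ and constants $\Lambda>1$ and $r_*>0$ such that
\begin{equation}\label{eq:g}
g(\varphi(p))=\Lambda\,g(p)\quad\text{and}\quad\|g(p)\|\ge r_*\qquad\text{whenever }\rho(p)\ge1.
\end{equation}
\end{lemma}
\begin{proof}
Since $h$ is tame, we can choose successively $r>0$, $s>2$ and $r_*>2r$ with
$$h(W_2)\subseteq V_r,\qquad V_{2r}\subseteq h(W_s),\qquad h(W_{2s})\subseteq V_{r_*}.$$
Let $\Lambda=r_*/r$. Let $b$ be a radial map of $W$ whose profile equals $2t$ for $t\le1$, takes the value $s$ at $t=2$, and equals $t$ for $t\ge2s$. Let $a$ be a radial map of $V$ whose profile equals $t$ for $t\le r$ and $\Lambda t$ for $t\ge2r$. The tame bijection $\chi\triangleq a\,h\,b\,h^{-1}$ of $V$ has three properties.
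\begin{itemize}
\item[(i)] $\chi h\varphi^{-1}=h$ on $W_2$. Indeed, $b=\varphi$ on $W_1$, and $a$ is the identity on $h(W_2)$.
\item[(ii)] $\chi(v)=\Lambda v$ if $\|v\|>r_*$. Indeed, $h^{-1}(v)\notin W_{2s}$ is fixed by $b$, and $\|v\|>2r$.
\item[(iii)] $\chi(h(W_2))=a(h(W_s))\supseteq a(V_{2r})\supseteq V_{r_*}$.
\end{itemize}
As $\chi$ is a bijection, taking complements in (ii) gives $\chi(V_t)=V_{\Lambda t}$ for all $t\ge r_*$.

Consider the tame bijections $g_n\triangleq\chi^nh\,\varphi^{-n}$ for $n\ge0$. By (i), $g_{n+1}=g_n$ on $W_{2^{n+1}}$. Hence there is an injective map $g_\infty:W\to V$ that equals $g_n$ on $W_{2^{n+1}}$ for every $n$. By (iii),
\begin{equation}\label{eq:exhaust}
g_\infty(W_{2^{n+1}})=\chi^n(h(W_2))\supseteq V_{\Lambda^{n-1}r_*}\qquad\text{for }n\ge1.
\end{equation}
Thus $g_\infty$ is onto, and its inverse equals $g_n^{-1}$ on $V_{\Lambda^{n-1}r_*}$. It follows that $g_\infty$ is tame.

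From $g_{n+1}\varphi=\chi g_n$ we get $g_\infty\varphi=\chi g_\infty$. If $\rho(p)>4$, then $\|g_\infty(p)\|>r_*$ by \eqref{eq:exhaust} with $n=1$, and (ii) gives $g_\infty(\varphi(p))=\Lambda g_\infty(p)$. Therefore $g\triangleq g_\infty\varphi^2$ satisfies \eqref{eq:g} for $\rho(p)>1$, and by continuity also for $\rho(p)=1$.
\end{proof}

We next extend the behavior of $g$ at infinity to all scales.

\begin{lemma}\label{lem:G}
There is a bijection $G:\{\rho>0\}\to V\setminus\{0\}$ such that $G=g$ on $\{\rho\ge1\}$ and $G\varphi=\Lambda G$. Both $G$ and $G^{-1}$ are Lipschitz on annular sets and map them to annular sets.
\end{lemma}
\begin{proof}
Set $G(p)=\Lambda^{-n}g(\varphi^n(p))$ for any $n\ge0$ with $2^n\rho(p)\ge1$. By \eqref{eq:g} this does not depend on $n$, it never vanishes, and $G\varphi=\Lambda G$. A single $n$ serves for all the points of an annular set, so $G$ is injective and is Lipschitz on annular sets.

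Given an annular subset of $V$, choose $n\ge0$ such that $\Lambda^nv$ lies outside the bounded set $g(W_1)$ for all its points $v$. Then $v=G\big(\varphi^{-n}g^{-1}(\Lambda^nv)\big)$. Hence $G$ is onto, and $G^{-1}$ is Lipschitz on annular sets.

Finally, let $r^*$ bound $\|g\|$ on $W_2$. For $k\in\ZZ$ and $2^k\le\rho(p)\le2^{k+1}$ we have $r_*\Lambda^k\le\|G(p)\|\le r^*\Lambda^k$. Thus annular sets correspond to each other under $G$.
\end{proof}

\subsection{Filling in the point at infinity}
Let $\widehat V\triangleq V\cup\{\infty\}$, with the chordal metric
$$q(v,v')=\frac{\|v-v'\|}{\sqrt{1+\|v\|^2}\,\sqrt{1+\|v'\|^2}},\qquad q(v,\infty)=\frac1{\sqrt{1+\|v\|^2}}.$$
On each bounded subset of $V$, this metric is bi-Lipschitz equivalent to the norm distance. The inversion $j(v)=v/\|v\|^2$, which exchanges $0$ and $\infty$, is an isometry of $\widehat V$. We denote by $\iota(m,x)\triangleq(m,j(x))$ the corresponding isometry of $S\times\widehat V$, and we put $\rho=\infty$ on $S\times\{\infty\}$.

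The map $g$ does not extend bijectively to $S\times\widehat V$, since it would collapse $S\times\{\infty\}$ to a point. We therefore keep $g$ on $W_1$, and use a reflected copy of this restriction on the other half of $S\times\widehat V$.

\begin{proposition}\label{prop:compact}
There is a bi-Lipschitz bijection $F:S\times\widehat V\to\widehat V$.
\end{proposition}
\begin{proof}
Define $\kappa:V\to V$ by $\kappa(0)=0$ and $\kappa=j\,G\,\iota\,G^{-1}$ on $V\setminus\{0\}$. This is a bijection, with inverse $G\,\iota\,G^{-1}j$ on $V\setminus\{0\}$. Since $\iota\varphi=\varphi^{-1}\iota$ and $j(\Lambda^{-1}v)=\Lambda\,j(v)$, we have $\kappa(\Lambda v)=\Lambda\kappa(v)$, and the same holds for $\kappa^{-1}$. Each of the factors $j,G,\iota,G^{-1}$ preserves annular sets and is Lipschitz on them for the norm distances. By Lemma \ref{lem:homog}, $\kappa$ is bi-Lipschitz on $V$.

Cover $S\times\widehat V$ by the closed sets $P_1=W_1$ and $P_2=\{1\le\rho\le\infty\}=\iota(P_1)$, and put
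$$F\triangleq g\quad\text{on }P_1,\qquad\qquad F\triangleq j\,\kappa\,g\,\iota\quad\text{on }P_2.$$
By the definition of $\kappa$,
\begin{equation}\label{eq:reflect}
j\kappa(0)=\infty\qquad\text{and}\qquad j\kappa(G(p))=G(\iota(p))\quad\text{for }0<\rho(p)<\infty.
\end{equation}
On $P_1\cap P_2=\{\rho=1\}$ we have $\iota(p)=p$ and $g(p)=G(p)$, so the two definitions of $F$ agree.

Each restriction $F|_{P_i}$ is a bi-Lipschitz embedding for the chordal metrics. For $P_1$ this holds because $g$ is tame and $W_1$ is bounded. For $P_2$ we use in addition that $\kappa$ is bi-Lipschitz on the bounded set $g(W_1)$, and that $\iota$ and $j$ are isometries.

It remains to identify the images $Q_i=F(P_i)$. The set $Q_1=g(W_1)$ is the complement in $V$ of $g(\{1<\rho<\infty\})=G(\{1<\rho<\infty\})$. Hence
$$Q_1=\{0\}\cup G(\{0<\rho\le1\}),$$
and \eqref{eq:reflect} gives
$$Q_2=j\kappa(Q_1)=\{\infty\}\cup g(\{1\le\rho<\infty\}).$$
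Since $g$ is a homeomorphism and $Q_1$ is bounded, both sets are closed in $\widehat V$. They cover $\widehat V$, and their intersection is $g(\{\rho=1\})=F(P_1\cap P_2)$. Therefore $F$ is a bijection, and $F^{-1}$ is Lipschitz on each $Q_i$.

The spaces $\widehat V$ and $S\times\widehat V$ are quasiconvex by Lemma \ref{lem:stereo}. Applying Lemma \ref{lem:glue} to $F$ and to $F^{-1}$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}
Take $V=Y\times[0,\infty)$. By Lemma \ref{lem:stereo}, $\widehat V$ is bi-Lipschitz equivalent to $B$. Proposition \ref{prop:compact} then provides a bijection $\Phi:S\times B\to B$ such that $\Phi$ and $\Phi^{-1}$ are $A$-Lipschitz for some $A\ge1$. For an orthogonal operator $U$ define
$$T_U\big(\Phi(m,x)\big)\triangleq\Phi(Um,x).$$
This is a group action. The map $(m,x)\mapsto(Um,x)$ is an isometry, so $T_U$ is $K$-Lipschitz with $K=A^2$. For $u=\Phi(m,x)$ we have $\|u-T_Uu\|\ge\|m-Um\|/A$, which implies \eqref{eq:disp}.
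\end{proof}

\noindent{\sc Remark.} Taking $V=Y$ instead, the same argument shows that $S\times S$ is bi-Lipschitz equivalent to $S$.

\section{Periodic maps without fixed points}\label{sec:4}

\subsection{Proof of Theorem \ref{thm:gamma}}
\begin{proof}
We begin with the upper bound. Write $n=pk$. Identify $H$ with $H\oplus H$, and let $U$ be the rotation of the two factors by the angle $2\pi/p$. Then $U^p=I$ and $\|m-Um\|=2\sin(\pi/p)$ on $S$. By Theorem \ref{thm:main}, $\tau=T_U$ is a $K$-Lipschitz self-map of $B$ with $\tau^p=I$ and no fixed point.

Let $\theta=K^{1/k}$ and equip $H^k$ with the norm $\big(\sum_{i=1}^k\theta^{2i}\|u_i\|^2\big)^{1/2}$. This space is isometric to $H$. On the bounded closed convex set $B^k$ define
$$T(u_1,\ldots,u_k)\triangleq(\tau u_k,u_1,\ldots,u_{k-1}).$$
Moving a coordinate one place to the right multiplies its weight by $\theta$. The last coordinate is expanded by a factor at most $K$, while its weight is multiplied by $\theta^{1-k}$, and $K\theta^{1-k}=\theta$. Thus $T$ is $\theta$-Lipschitz. The map $T^k$ applies $\tau$ to every coordinate, so $T^n=I$ and $T$ has no fixed point. This gives $\gamma_n(H)\le K^{p/n}$.

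For the lower bound, let $\ell=1+\frac1{3n}$ and let $T$ be an $\ell$-Lipschitz self-map of a nonempty closed convex set $C$, with $T^n=I$. Fix $u\in C$ and put $d=\|u-Tu\|$. The orbit of $u$ is a cycle of $n$ steps, each of length at most $\ell^{n-1}d$, so its diameter satisfies $\Delta\le\frac n2\,\ell^{n-1}d$. Let $\alpha=(2-\ell)/\ell\in(0,1)$. Since $\alpha\ell<1$, the contraction principle gives $v\in C$ with
$$v=(1-\alpha)u+\alpha Tv.$$
The numbers $a_i=\|T^iu-Tv\|$, indexed by $i\in\ZZ/n\ZZ$, satisfy
$$a_i\le\ell\,\|T^{i-1}u-v\|\le\ell(1-\alpha)\Delta+\alpha\ell\,a_{i-1}.$$
As $\ell(1-\alpha)=2(\ell-1)$ and $1-\alpha\ell=\ell-1$, we obtain $\max_ia_i\le2\Delta$. Consequently
$$\|v-Tv\|=(1-\alpha)\,a_0\le2n(\ell-1)\,\ell^{n-2}d\le\tfrac23e^{1/3}d,\qquad\|v-u\|=\alpha\,a_0\le n\,e^{1/3}d.$$
Because $\frac23e^{1/3}<1$, iterating $u\mapsto v$ produces a Cauchy sequence whose limit is a fixed point. Hence $\gamma_n\ge1+\frac1{3n}$.

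The last two assertions follow by taking $p=n$ and $p=2$, respectively.
\end{proof}

\subsection{The whole space and other balls}
\begin{proposition}\label{prop:whole}
There are a Lipschitz involution $T:H\to H$ and a constant $c>0$ such that $\|v-Tv\|\ge c\,(1+\|v\|)$ for all $v\in H$.
\end{proposition}
\begin{proof}
Take $V=Y$, which is isometric to $H$. Let $\sigma(m,x)=(-m,x)$ and $T=g\sigma g^{-1}$. Since $g$ is tame, $T$ is Lipschitz on $g(W_1)$. On $g(\{\rho\ge1\})$ it coincides with $G\sigma G^{-1}$. Extended by $0\mapsto0$, the latter map commutes with multiplication by $\Lambda$, so it is Lipschitz by Lemmas \ref{lem:G} and \ref{lem:homog}. Lemma \ref{lem:glue} now shows that $T$ is Lipschitz on $V$.

The set $g(W_2)$ is bounded and $T$-invariant, $g^{-1}$ is Lipschitz on it, and $\sigma$ moves every point by $2$. Thus $\|v-Tv\|\ge c_0>0$ on $g(W_2)$. Any other point has the form $v=\Lambda^kv_0$ with $k\ge1$ and $v_0\in g(\{1\le\rho\le2\})$, and then $\|v-Tv\|=\Lambda^k\|v_0-Tv_0\|\ge c_0\Lambda^k$. Since $v_0$ stays bounded, the estimate follows.
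\end{proof}

\begin{corollary}
If a Banach space $X$ has a subspace isomorphic to $\ell^2$, then $\sup_n\gamma_n(X)<\infty$. If this subspace is complemented, as for $X=L^p[0,1]$ with $1<p<\infty$, then the unit ball of $X$ has a Lipschitz involution with positive minimal displacement.
\end{corollary}
\begin{proof}
For the first claim, transport the maps $T_U$ by the isomorphism. For the second, write $X\cong\ell^2\oplus Z$. Unit balls of equivalent norms are bi-Lipschitz equivalent by a radial map, so the ball of $X$ is bi-Lipschitz equivalent to the product of the balls of $\ell^2$ and $Z$. On this product use $T_{-I}\times\mathrm{id}$.
\end{proof}

\noindent{\sc Remarks.}\\[0.5ex]
$a)$ The Mazur map is a uniform homeomorphism from the unit ball of $\ell^p$ or $L^p[0,1]$, $1\le p<\infty$, onto a Hilbert ball \cite[Chapter 9]{BL}. Hence all these balls have uniformly continuous involutions with positive minimal displacement.\\[0.5ex]
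$b)$ We have not tried to optimize $K$. Our results do not determine $\gamma_2$ or $\gamma_2(H)$, and they do not show that $\gamma_n\to1$ along the primes. Nor do they decide whether $B$ and $S$ are themselves bi-Lipschitz equivalent.

\appendix
\section{Basic facts on Lipschitz maps}\label{app}
A metric space is \emph{quasiconvex} if, for some constant $Q$, any two points are joined by a path of length at most $Q$ times their distance. Convex sets and the sphere $S$ are quasiconvex. The property is preserved by finite products and by bi-Lipschitz bijections.

\begin{lemma}\label{lem:glue}
Let a quasiconvex space be the union of two closed sets $X_1$ and $X_2$. A map that is Lipschitz on each $X_i$ is Lipschitz on the whole space.
\end{lemma}
\begin{proof}
Let $f$ be $M$-Lipschitz on both sets, and take $p\in X_1$ and $p'\in X_2$. A path from $p$ to $p'$ of length at most $Q\,d(p,p')$ meets $X_1\cap X_2$ at some point $p''$, by connectedness. Then
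$$d(f(p),f(p'))\le M\big(d(p,p'')+d(p'',p')\big)\le MQ\,d(p,p').\qedhere$$
\end{proof}

\begin{lemma}\label{lem:homog}
Let $f:V\to V$ be Lipschitz on annular sets, with $f(\Lambda v)=\Lambda f(v)$ for all $v$ and some $\Lambda>1$. Then $f$ is Lipschitz.
\end{lemma}
\begin{proof}
We have $f(0)=0$, and $f$ is bounded on $\{1\le\|v\|\le\Lambda\}$. By scaling, $\|f(v)\|\le M\|v\|$ for all $v$ and some $M$. To estimate $\|f(v)-f(v')\|/\|v-v'\|$ we may assume, again by scaling, that $\|v'\|\le\|v\|$ and $1\le\|v\|\le\Lambda$. If $\|v'\|\ge\frac12$, both points lie in a fixed annular set. Otherwise $\|v-v'\|\ge\frac12$, and the quotient is at most $4M\Lambda$.
\end{proof}

\begin{lemma}\label{lem:stereo}
The function $q$ is a metric on $\widehat V$, and $j$ is an isometry for it. The space $\widehat V$ is bi-Lipschitz equivalent to $S$ if $V=Y$, and to $B$ if $V=Y\times[0,\infty)$. In both cases it is quasiconvex.
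\end{lemma}
\begin{proof}
Let $E$ be the Hilbert space spanned by $V$, and define $s:\widehat V\to E\oplus\RR$ by
$$s(v)=\frac{(v,\|v\|^2)}{1+\|v\|^2},\qquad s(\infty)=(0,1).$$
A direct computation gives $\|s(v)-s(v')\|=q(v,v')$. The map $s$ turns $j$ into the reflection $(u,t)\mapsto(u,1-t)$. Its image is the sphere with center $(0,\frac12)$ and radius $\frac12$ if $V=Y$, and a closed hemisphere of this sphere if $V$ is a half-space.

A closed unit hemisphere $\{(u,t):\|u\|^2+t^2=1,\ t\ge0\}$ is mapped onto the closed unit ball of its equatorial hyperplane by $(u,t)\mapsto u/(1+t)$. This map and its inverse $w\mapsto(2w,1-\|w\|^2)/(1+\|w\|^2)$ are Lipschitz. All the Hilbert spaces involved have the same dimension as $H$, so they are isometric to $H$.
\end{proof}

\end{document}
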